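\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cM}{\mathcal M}

\title{Recoloring inequalities and products of two Schur functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shuffle the boundary words of two partitions and color each letter according to its origin. Changing some colors produces a new pair of partitions. We determine which changes increase the product of the two Schur functions, in the Schur positivity order, for every spacing of the letters. They are exactly the changes that are constant on the levels of a height function, and the levels may be chosen independently for rows and for columns. The proof rests on a decomposition of $s_\lambda s_\mu$ into characters of explicit symmetric group modules. We also classify the Schur positive transfers between one row of each factor, and show that a tensor product of two irreducible representations of a simple Lie algebra is determined by its set of constituents.
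\end{abstract}

\maketitle

\section{Introduction}

The Littlewood--Richardson coefficients, defined by $s_\lambda s_\mu=\sum_\nu c^\nu_{\lambda,\mu}s_\nu$, are tensor product multiplicities for general linear groups and intersection numbers on Grassmannians. Hodges and Yin \cite{HY} proved that two natural families of products $s_\lambda s_\mu$ satisfy no linear relation, namely those with $\lambda+\mu$ fixed and those with $\lambda,\mu$ complementary in a rectangle. The next question is which linear \emph{inequalities} such products satisfy. Write $f\ge_s g$ if $f-g$ is Schur positive. Bergeron and McNamara \cite{BM} asked which operations on a pair of partitions increase the product in this order.

Lam, Postnikov, and Pylyavskyy \cite{LPP} showed that passing to the union and intersection of the two diagrams does so. Speyer \cite{Sp} proved their conjecture on pairs with a fixed sum, and Le and Nguyen \cite{LN} extended it to skew shapes. Fomin, Fulton, Li, and Poon \cite[Conjecture~5.1]{FFLP} proposed a further operation, studied in \cite{BBR}. This paper introduces a family of operations that act independently on rows and columns, and determines which of them give inequalities.

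Let $\lambda,\mu\subseteq(q^p)$. The \emph{boundary word} of $\lambda$ has $p$ letters $P$ and $q$ letters $H$, with exactly $\lambda_k$ letters $H$ to the right of the $k$th $P$. Its positions are called \emph{sites}. A site has type $F$ if both words have $P$ there, type $E$ if both have $H$, type $L$ if only $\lambda$ has $P$, and type $M$ if only $\mu$ has $P$.

The subword of types $L$ and $M$ is the \emph{skeleton} of $(\lambda,\mu)$. It has equally many $L$'s and $M$'s, and the pairs with a given skeleton are obtained by inserting $F$'s and $E$'s arbitrarily. The \emph{height} of a prefix of the skeleton is its number of $L$'s minus its number of $M$'s. The \emph{level} of a position is the larger of the heights just before and just after it.

Now \emph{shuffle} the two boundary words, writing at each site first the letter of $\mu$, in color $1$, and then the letter of $\lambda$, in color $0$. Given sets $S,T$ of positions of the skeleton, change the color of the $P$ at each site in $S$ and of the $H$ at each site in $T$. The subwords of colors $0$ and $1$ are then the boundary words of two partitions $\lambda^{S,T}$ and $\mu^{S,T}$. These do not depend on $p$ and $q$.

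\begin{theorem}\label{thm-main}
Let $S,T$ be sets of positions of a skeleton $\sigma$. The following are equivalent.
\begin{enumerate}
\item[(i)] $s_{\lambda^{S,T}}s_{\mu^{S,T}}\ge_s s_\lambda s_\mu$ for every pair $(\lambda,\mu)$ with skeleton $\sigma$.
\item[(ii)] Each of $S$ and $T$ is a union of levels.
\end{enumerate}
\end{theorem}

A skeleton with $d$ levels thus has exactly $4^d$ valid rules. For example, $((3,3,2),(1))$ has skeleton $LLMLMM$, with levels $1,2,2,2,2,1$. Taking $S$ to be level $1$ and $T$ to be level $2$ gives $s_{211}s_{221}\ge_s s_{332}s_1$.

Three particular rules have appeared before. If $S=T$ consists of the levels $\le0$, we obtain the union and intersection of \cite{LPP}. If $S=\varnothing$ and $T$ is level $1$, one box moves from $\lambda_k$ to $\mu_k$ whenever $\lambda_k>\mu_k$; this is a case of \cite{Sp}. If $S=\varnothing$ and $T$ is everything, the new parts are
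\[
\lambda_k-k+\#\{l:\mu_l-l\ge\lambda_k-k\},\qquad
\mu_l-l+1+\#\{k:\lambda_k-k>\mu_l-l\},
\]
which is the operation of \cite{FFLP}.

The proof of Theorem~\ref{thm-main} passes through a decomposition of the product. A \emph{diagram} labels some sites by $F$, some by $E$, and joins the others in pairs by noncrossing arcs. Let $\cM(\lambda,\mu)$ be the set of diagrams that have the same $F$ and $E$ sites as $(\lambda,\mu)$ and in which every arc joins an $L$ to an $M$. In Section~\ref{sec-prelim} we attach to each diagram $m$ an explicit symmetric group module, with characteristic $\varphi_m$.

\begin{theorem}\label{thm-core}
Let $\lambda,\mu$ be partitions.
\begin{enumerate}
\item[(i)] $s_\lambda s_\mu=\sum_{m\in\cM(\lambda,\mu)}\varphi_m$.
\item[(ii)] For any $S,T$, one has $s_{\lambda^{S,T}}s_{\mu^{S,T}}\ge_s\sum_m\varphi_m$, where the sum is over those $m\in\cM(\lambda,\mu)$ for which both $S$ and $T$ are unions of arcs.
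\end{enumerate}
\end{theorem}

A decomposition of the form (i), with Temperley--Lieb immanants as summands, is due to Rhoades and Skandera \cite{RS05,RS06}. It underlies \cite{LPP}, and Nguyen and Pylyavskyy \cite{NP} gave a combinatorial proof of its positivity. That decomposition gives inequalities for $S=T$. The modules constructed here also control the case $S\ne T$.

To prove (ii), we let the rows and columns of the two colors collide in pairs, in the spirit of the fusion product of Feigin and Loktev \cite{FL}. The limit attached to $m$ no longer depends on the coloring, and the different limits form a triangular system. For (i), a branching argument shows that nothing is lost in the limit. It uses row and column operations modeled on those of James and Peel \cite{JP}, and a triangular choice of corners like that of Liu \cite{Liu}.

The operations also preserve the family of products studied by Kleber, Hodges, and Yin.

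\begin{corollary}\label{cor-rect}
If $\lambda,\mu$ are complementary in $(q^p)$ and $S,T$ are unions of levels, then $\lambda^{S,T},\mu^{S,T}$ are complementary in $(q^p)$. Their product is strictly larger than $s_\lambda s_\mu$ unless the unordered pair is unchanged.
\end{corollary}

The necessity in Theorem~\ref{thm-main} comes from the smallest constituents of a tensor product. The same tool gives two further results, which are independent of Theorem~\ref{thm-core}. The first settles the question of Bergeron and McNamara for transfers between single rows.

\begin{theorem}\label{thm-row}
Let $r\ge1$, and suppose that partitions $\lambda',\mu'$ are obtained by moving $r$ boxes from row $k$ of $\lambda$ to row $l$ of $\mu$. The following are equivalent.
\begin{enumerate}
\item[(i)] $s_{\lambda'}s_{\mu'}\ge_s s_\lambda s_\mu$.
\item[(ii)] Every Schur function occurring in $s_\lambda s_\mu$ occurs in $s_{\lambda'}s_{\mu'}$.
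\item[(iii)] $k\ge l$, and $\lambda_j-\mu_{j-k+l}\le\lambda_k-\mu_l-r$ for all $j>k-l$ with $j\ne k$.
\end{enumerate}
\end{theorem}

The second shows that, for two factors, Rajan's unique decomposition theorem \cite{Ra} does not need multiplicities.

\begin{theorem}\label{thm-rigid}
For a complex simple Lie algebra, the set of irreducible constituents of $V(\lambda)\otimes V(\mu)$ determines the unordered pair $\{\lambda,\mu\}$.
\end{theorem}

These results fall short of a description of $\ge_s$ on all products. Theorem~\ref{thm-main} classifies the rules that work for every spacing, and an individual pair may satisfy further inequalities. We do not treat skew shapes, and only Theorem~\ref{thm-rigid} concerns other root systems.

\subsection{Outline}
Section~\ref{sec-prelim} defines the modules and proves two lemmas of linear algebra. Section~\ref{sec-lower} proves Theorem~\ref{thm-core}(ii). Section~\ref{sec-branch} proves Theorem~\ref{thm-core}(i), the sufficiency in Theorem~\ref{thm-main}, and Corollary~\ref{cor-rect}. Section~\ref{sec-minimal} proves the necessity in Theorem~\ref{thm-main}, followed by Theorems~\ref{thm-row} and~\ref{thm-rigid}.

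\section{Preliminaries}\label{sec-prelim}

This section attaches a module to an exterior product, and an exterior product to a diagram. All vector spaces are complex and finite-dimensional.

\subsection{Modules of exterior products}

Regard $\omega\in\bigwedge^n(R\otimes Q)$ as an antisymmetric tensor, hence as an element of $R^{\otimes n}\otimes Q^{\otimes n}$. It defines an $S_n$-map $(Q^*)^{\otimes n}\otimes\mathrm{sgn}\to R^{\otimes n}$. Let $\ch\omega$ be the Frobenius characteristic of the image, and let $\rk\omega$ be its dimension. Applying $\xi\in R^*$ and $\eta\in Q^*$ to the first tensor factors gives the interior product of $\omega$ with $\xi\otimes\eta$.

Suppose that $R$ and $Q$ have bases indexed by the rows and columns of a set of boxes, and that $\omega$ is the exterior product of the basis tensors of these boxes. The image is then spanned by polytabloids, so it is the Specht module of that set. If the set consists of the Young diagrams of $\lambda$ and $\mu$, placed in disjoint rows and columns, then $\ch\omega=s_\lambda s_\mu$; see \cite{JP}.

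\begin{lemma}\label{lem-tri}
Let $u_1,\dots,u_N$ and $v_1,\dots,v_N$ be linear maps defined on $R^{\otimes n}$ and $Q^{\otimes n}$, whose entries are Laurent polynomials in $t$. Suppose that $(u_i\otimes v_j)\omega$ has a limit $\omega_{ij}$ at $t=0$ for all $i,j$, and that $\omega_{ij}=0$ for $i<j$. Then $\rk\omega\ge\sum_i\rk\omega_{ii}$. If the maps are $S_n$-equivariant, then $\ch\omega\ge_s\sum_i\ch\omega_{ii}$.
\end{lemma}

\begin{proof}
For $t\ne0$, the block matrix $((u_i\otimes v_j)\omega)$ factors through $\omega$, so its rank is at most $\rk\omega$. Rank cannot increase in a limit, and the rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks. In the equivariant case, apply this to each multiplicity space.
\end{proof}

\subsection{The matrix of a diagram}

Let $k$ be a matrix with entries in $\{0,1,2\}$. Let $R$ have basis vectors $e_x,e'_x$ for each row $x$, and let $Q$ have basis vectors $f_y,f'_y$ for each column $y$. Set
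\[
A_{xy}=e_x\otimes f_y,\qquad B_{xy}=e'_x\otimes f_y+e_x\otimes f'_y .
\]
Let $\omega(k)$ be the exterior product of the $A_{xy}$ with $k(x,y)\ge1$ and the $B_{xy}$ with $k(x,y)=2$. It is defined up to sign.

The \emph{rows} of a diagram $m$ are its $F$ sites and its arcs. Its \emph{columns} are its $E$ sites and its arcs. Define
\[
k_m(x,y)=\begin{cases}
2,& x\text{ lies entirely to the left of }y,\\
0,& x\text{ lies entirely to the right of }y,\\
1,& x=y,\text{ or one encloses the other},
\end{cases}
\qquad\qquad \varphi_m=\ch\omega(k_m).
\]

\begin{example}
The pair $((2,1),(1))$ has site word $LMLM$ and two diagrams. For the nested one, $k_m$ is the $2\times2$ matrix of ones, so $\varphi_m=s_{22}$. For the other, $k_m=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, and Theorem~\ref{thm-core} gives $\varphi_m=s_{31}+s_{211}$.
\end{example}

\subsection{Row and column operations}

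For distinct rows $x,z$, the \emph{row operation} $(x,z;0)$ sends $e_x\mapsto e_x+\tau e_z$ and $e'_x\mapsto e'_x+\tau e'_z$. The row operation $(x,z;1)$ sends $e'_x\mapsto e'_x+\tau e_z$. All other basis vectors are fixed. Column operations are defined in the same way on $Q$.

\begin{lemma}\label{lem-op}
The image of $\omega(k)$ under the row operation $(x,z;j)$ is a polynomial in $\tau$ of degree
\[
\sum_y\max\bigl(k(x,y)-k(z,y)-j,\,0\bigr).
\]
Its leading coefficient is $\pm\omega(\tilde k)$, where $\tilde k$ is obtained by replacing $(k(x,y),k(z,y))$ with $(k(z,y)+j,\,k(x,y)-j)$ in every column that contributes positively. The analogous statement holds for column operations.
\end{lemma}

\begin{proof}
The operation acts on each column separately. For $j=0$ it adds $\tau A_{zy}$ to $A_{xy}$ and $\tau B_{zy}$ to $B_{xy}$. For $j=1$ it adds $\tau A_{zy}$ to $B_{xy}$. An added vector survives in the exterior product exactly when it is not already a factor.
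\end{proof}

\section{The lower bound}\label{sec-lower}

This section proves Theorem~\ref{thm-core}(ii). Fix $\lambda,\mu,S,T$, and give the shuffled word its new colors. Let $\cM'$ be the set of diagrams in $\cM(\lambda,\mu)$ for which $S$ and $T$ are unions of arcs.

A diagram $m\in\cM'$ groups the letters $P$ into pairs, one for each row, and the letters $H$ into pairs, one for each column. Every pair contains both colors.

Let $R_0$ and $Q_0$ have the letters $P$ and the letters $H$ as bases. Let $\omega$ be the exterior product of the tensors $P\otimes H$ for which the two letters have the same color and $P$ precedes $H$. Then
\[
\ch\omega=s_{\lambda^{S,T}}s_{\mu^{S,T}} .
\]
For $m\in\cM'$, let $g_m$ send the letter of color $\gamma$ in row $x$ to $e_x+(-1)^\gamma t^2e'_x$. Let $h_m$ send the letter of color $\gamma$ in column $y$ to $f_y+(-1)^\gamma t^2f'_y$.

Let $x$ be a row of $m$ and $y$ a column of $m'$. Write $k_{m,m'}(x,y)$ for the number of colors $\gamma$ such that the $P$ of color $\gamma$ in $x$ precedes the $H$ of color $\gamma$ in $y$. Let $K(m,m')$ be the number of entries of $k_{m,m'}$ equal to $2$.

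\begin{lemma}\label{lem-limit}
The image of $\omega$ under $g_m\otimes h_{m'}$ is $t^{2K(m,m')}\bigl(C\,\omega(k_{m,m'})+O(t)\bigr)$ with $C\ne0$. If $m=m'$, no pair of $P$'s interleaves with a pair of $H$'s, and $k_{m,m}=k_m$.
\end{lemma}

\begin{proof}
An entry $1$ contributes the factor $A_{xy}+O(t^2)$. An entry $2$ contributes
\[
(A_{xy}+t^4e'_x\otimes f'_y+t^2B_{xy})\wedge(A_{xy}+t^4e'_x\otimes f'_y-t^2B_{xy})
=-2t^2A_{xy}\wedge B_{xy}+O(t^6).
\]

Now let $m=m'$. If $x\ne y$, their pairs do not interleave, because $m$ is noncrossing. If $x=y$, the four letters read $HPPH$ or $PHHP$. Two nested pairs give the entry $1$ whatever their colors are, and two disjoint pairs give $2$ or $0$.
\end{proof}

\begin{lemma}\label{lem-potential}
There are integers $\alpha_m,\beta_m$ and a total order on $\cM'$ such that $2K(m,m')\ge\alpha_m+\beta_{m'}$, with equality if $m=m'$ and strict inequality if $m<m'$.
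\end{lemma}

\begin{proof}
For a letter $h$ of type $H$, let $\kappa_m(h)$ be the number of rows of $m$ whose two letters both precede $h$. Consider a column $y$ of $m'$, with letters $h$ before $h'$, and let $\gamma$ be the color of $h$. Let $\ell_y$ be the number of $P$'s of color $\gamma$ between $h$ and $h'$.

The number $K_y$ of entries $2$ in column $y$ counts the rows whose letter of color $\gamma$ precedes $h$ and whose other letter precedes $h'$. Hence
\begin{equation}\label{eq-two}
K_y\ge\kappa_m(h),\qquad K_y\ge\kappa_m(h')-\ell_y .
\end{equation}
The first inequality is strict exactly when some row has its letter of color $\gamma$ before $h$ and its other letter between $h$ and $h'$. The second is strict exactly when some row has its letter of color $\gamma$ between $h$ and $h'$ and its other letter after $h'$.

Add the two inequalities and sum over $y$. This gives the required bound with $\alpha_m=\sum_h\kappa_m(h)$ and $\beta_{m'}=-\sum_y\ell_y$. Strictness requires interleaving pairs, so equality holds for $m=m'$.

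To define the order, \emph{mark} both endpoints of every arc whose left endpoint has type $M$. A site is a left endpoint exactly when it is a marked $M$ or an unmarked $L$, so the marks determine the diagram. Put $m<m'$ if the first site $s$ marked in only one of them is marked in $m$. The two diagrams then agree to the left of $s$. At $s$, one of them closes the last open arc, which began at a site $s_0$, while the other opens a new arc.

\smallskip\noindent\emph{Case 1: $s$ has type $M$.} Then $m'$ has the arc $y=(s_0,s)$, and the letters at these two sites read $HPPH$. The two $P$'s have different colors, because $m'\in\cM'$. In $m$, both are paired with letters to the right of $s$. One of them has the color of the first $H$, so the second inequality in \eqref{eq-two} is strict.

\smallskip\noindent\emph{Case 2: $s$ has type $L$.} Then $m$ has the arc $x=(s_0,s)$, and the letters read $PHHP$. The two $H$'s have different colors, because $m\in\cM'$. In $m'$, both are paired with letters to the right of $s$. One of them has the color of the first $P$, and for its column the first inequality in \eqref{eq-two} is strict.
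\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-core}(ii)]
Let $n$ be the degree of $\omega$. Apply Lemma~\ref{lem-tri} to $u_m=t^{-\alpha_m}g_m^{\otimes n}$ and $v_m=t^{-\beta_m}h_m^{\otimes n}$. By Lemmas~\ref{lem-limit} and~\ref{lem-potential}, all limits exist, they vanish for $m<m'$, and the diagonal limits are nonzero multiples of $\omega(k_m)$.
\end{proof}

\section{The branching argument}\label{sec-branch}

Taking $S=T=\varnothing$ above gives $s_\lambda s_\mu\ge_s\sum_m\varphi_m$. To obtain equality, it remains to compare dimensions. We do so by removing one box at a time.

\subsection{Children of a diagram}

The \emph{children} of $m$ at the gap between sites $s$ and $s+1$ form the following multiset.
\begin{enumerate}
\item[(a)] If $s$ is an endpoint and $s+1$ is $E$, or if $s$ is $F$ and $s+1$ is an endpoint, there is one child. It is obtained by interchanging the two sites.
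\item[(b)] If $(s,s+1)$ is an arc, there is one child. It is obtained by replacing the arc with $EF$.
\item[(c)] If the two sites are $FE$, the children are two copies of $m^\circ$ and one diagram $m_c$ for each visible arc $c$.
\end{enumerate}
In (c), $m^\circ$ is obtained by joining $s$ to $s+1$. An arc $c$ is \emph{visible} if every other arc encloses both $c$ and the gap, or neither. The diagram $m_c$ is obtained by deleting $c$ and joining its endpoints to $s$ and $s+1$ without crossings. Other gaps have no children.

\begin{lemma}\label{lem-children}
Consider triples $(\lambda^-,\mu^-,m^-)$, where $(\lambda^-,\mu^-)$ is obtained by removing one box from $(\lambda,\mu)$ and $m^-\in\cM(\lambda^-,\mu^-)$. These triples can be assigned injectively to children of diagrams in $\cM(\lambda,\mu)$, so that each triple is assigned a child equal to $m^-$.
\end{lemma}

\begin{proof}
Removing a box replaces $PH$ by $HP$ in one boundary word. On site types, the possible changes are
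\[
LE\to EL,\quad ME\to EM,\quad FL\to LF,\quad FM\to MF,\quad LM\to EF,\quad ML\to EF,
\]
together with $FE\to LM$ and $FE\to ML$. The first six correspond to (a) and (b).

In the last two cases, if $(s,s+1)$ is an arc of $m^-$, then $m^-=m^\circ$ for a unique $m$. The two cases use the two copies. Otherwise the partners of $s$ and $s+1$ have opposite types. Joining them gives a diagram $m\in\cM(\lambda,\mu)$ with a visible arc $c$ such that $m^-=m_c$. The pair $(m,c)$ determines the types of $s$ and $s+1$, so no child is used twice.
\end{proof}

\subsection{The gap $FE$}

Suppose that $m$ has an $F$ site $b=s$ and an $E$ site $a=s+1$. The matrix $k^\circ$ of $m^\circ$ is obtained from $k_m$ by lowering the entry $(b,a)$ from $2$ to $1$. Put $\omega^\circ=\omega(k^\circ)$, and let $\omega^\dagger$ be obtained from $\omega^\circ$ by replacing the factor $A_{ba}$ with $B_{ba}$.

To each visible arc $c$ we attach a row operation and a column operation:
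\[
\begin{array}{l|cc}
\text{position of }c&\text{row operation}&\text{column operation}\\\hline
\text{left of the gap}&(c,b;1)&(a,c;1)\\
\text{right of the gap}&(b,c;1)&(c,a;1)\\
\text{around the gap}&(b,c;0)&(a,c;0)
\end{array}
\]
Let $d_c$ and $d'_c$ be the degrees in $\tau$ of the images of $\omega^\circ$ under these two operations. Let $U_c$ be the coefficient of $\tau^{d_c+1}$ in the tensor power of the row operation. Let $V_c$ be the coefficient of $\tau^{d'_c+1}$ in the tensor power of the column operation. By construction,
\begin{equation}\label{eq-kill}
(U_c\otimes1)\omega^\circ=(1\otimes V_c)\omega^\circ=0 .
\end{equation}

\begin{lemma}\label{lem-saddle}
For visible arcs $c,c'$, the tensor $(U_c\otimes V_{c'})\omega^\dagger$ is zero if $c\ne c'$, and is $\pm\omega(k_{m_c})$ if $c=c'$.
\end{lemma}

\begin{proof}
First apply the row operation of $c$. In $\omega^\circ$, column $a$ contributes nothing to the degree. In $\omega^\dagger$ it contributes $1$:
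\begin{itemize}
\item For $c$ on the left, the factors $A_{ca},B_{ca},B_{ba}$ have leading term $A_{ca},A_{ba},B_{ba}$.
\item For $c$ on the right, the factor $B_{ba}$ has leading term $A_{ca}$.
\item For $c$ around the gap, the factors $A_{ca},B_{ba}$ have leading term $A_{ca},B_{ca}$.
\end{itemize}
The other columns are the same in $\omega^\circ$ and $\omega^\dagger$. Thus $(U_c\otimes1)\omega^\dagger=\pm\omega(k^c)$ for a matrix $k^c$ that differs from $k^\circ$ only in rows $b$ and $c$.

Lemma~\ref{lem-op} describes the changes outside column $a$. If $c$ is on the left or right, both entries become $1$ in each column lying between $c$ and the gap. If $c$ is around the gap, then $(k(b,y),k(c,y))$ changes from $(2,1)$ to $(1,2)$ for each $y$ inside $c$ and to the right of $a$.

Next apply the column operation of $c'$. Its degree on $\omega(k^c)$ can differ from $d'_{c'}$ only through rows $b$ and $c$. Record their entries as $(k(b,a),k(b,c');\,k(c,a),k(c,c'))$.

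Suppose that $c$ is on the left or right, and that $c'$ is neither $c$ nor between $c$ and the gap. Passing from $k^\circ$ to $k^c$ then interchanges the two halves of the record, so the degree is unchanged. The remaining cases are as follows.
\[
\begin{array}{ll|ccc}
c&c'&k^\circ&k^c&\text{change in degree}\\\hline
\text{left}&\text{between}&(1,0;2,2)&(2,1;1,1)&0\\
\text{right}&\text{between}&(1,2;0,0)&(0,1;1,1)&0\\
\text{around}&\text{left}&(1,0;1,1)&(0,0;2,1)&0\\
\text{around}&\text{right}&(1,2;1,1)&(0,1;2,2)&0\\
\text{left}&c&(1,0;2,1)&(2,0;1,1)&1\\
\text{right}&c&(1,2;0,1)&(0,2;1,1)&1\\
\text{around}&c&(1,1;1,1)&(0,1;2,1)&1
\end{array}
\]
So $V_{c'}$ kills $\omega(k^c)$ when $c'\ne c$, and $V_c$ extracts the leading coefficient. It remains to identify this coefficient.

If $c$ is on the left or right, the final record is $(1,1;1,1)$. Each row between $c$ and the gap acquires entries $1$ in columns $a$ and $c$. This is the matrix of $m_c$, with row $b$ and column $a$ representing the inner new arc, and row $c$ and column $c$ representing the outer one.

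If $c$ is around the gap, the final record is $(0,1;1,2)$. For each row $x$ inside $c$ and to the left of $b$, the pair $(k(x,a),k(x,c))$ changes from $(2,1)$ to $(1,2)$. This is again the matrix of $m_c$. Now row $c$ and column $a$ represent the left new arc, and row $b$ and column $c$ represent the right one.
\end{proof}

\begin{proposition}\label{prop-branch}
For every diagram $m$, one has $\rk\omega(k_m)\ge\sum\rk\omega(k_{m^-})$, where the sum is over all children $m^-$ of $m$.
\end{proposition}

\begin{proof}
At a gap $(s,s+1)$ with children, let $x$ be the row containing $s$ and $y$ the column containing $s+1$. Stars denote dual basis vectors.

In cases (a) and (b), use the functional $(e'_x)^*$ if $x$ extends to the left of $s$, and $e_x^*$ otherwise. Use $(f'_y)^*$ if $y$ extends to the right of $s+1$, and $f_y^*$ otherwise. Their tensor product detects exactly one factor of $\omega(k_m)$. Deleting this factor lowers $k_m(x,y)$ by one and gives the matrix of the child.

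In case (c), contracting $\omega(k_m)$ with $e_b^*\otimes f_a^*$ gives $\pm\omega^\dagger$. Contracting with $(e'_b)^*\otimes f_a^*$ or $e_b^*\otimes(f'_a)^*$ gives $\pm\omega^\circ$, and contracting with $(e'_b)^*\otimes(f'_a)^*$ gives zero. Use, in this order, the pairs of maps
\[
\bigl((e'_b)^*,\,f_a^*\bigr),\qquad
\bigl(U_c\circ e_b^*,\,V_c\circ f_a^*\bigr)\ \text{for each visible }c,\qquad
\bigl(e_b^*,\,(f'_a)^*\bigr).
\]
By \eqref{eq-kill} and Lemma~\ref{lem-saddle}, they form a triangular system. Up to sign, its diagonal entries are $\omega^\circ$, the $\omega(k_{m_c})$, and $\omega^\circ$.

Finally, order the gaps from right to left. Consider a row functional used at $s$, belonging to $x$, and a column functional used at $s'<s$, belonging to $y$. Since $x$ contains $s$ and $y$ contains $s'+1\le s$, we have $k_m(x,y)\le1$. The contraction can therefore be nonzero only if both functionals are unprimed. In that case $x$ lies weakly to the right of $s$, and $y$ lies weakly to the left of $s'+1$. They cannot share a site, since they would then be the same arc. Hence $k_m(x,y)=0$, and the contraction vanishes.

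The whole system is thus triangular, and Lemma~\ref{lem-tri} applies.
\end{proof}

\subsection{Proofs of the inequalities}

\begin{proof}[Proof of Theorem~\ref{thm-core}(i)]
Let $G(\lambda,\mu)=\sum_{m\in\cM(\lambda,\mu)}\rk\omega(k_m)$. Then $G(\varnothing,\varnothing)=1$. Lemma~\ref{lem-children} and Proposition~\ref{prop-branch} give
\[
G(\lambda,\mu)\ge\sum G(\lambda^-,\mu^-),
\]
where the sum is over all removals of one box. The dimension of the module with characteristic $s_\lambda s_\mu$ satisfies the same recursion with equality, so it is at most $G(\lambda,\mu)$. Since $s_\lambda s_\mu\ge_s\sum_m\varphi_m$, the two sides are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}, (ii)$\Rightarrow$(i)]
An arc of a diagram in $\cM(\lambda,\mu)$ encloses equally many $L$'s and $M$'s, so its endpoints have the same level. A union of levels is therefore a union of arcs in every such diagram. Now compare the two parts of Theorem~\ref{thm-core}.
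\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rect}]
Complementary partitions have mutually reversed boundary words. Hence the colored shuffle is invariant under reversal combined with interchange of the colors. This symmetry preserves levels, so it survives the recoloring. Each level contains equally many $L$'s and $M$'s, so each color still has $p$ letters $P$ and $q$ letters $H$. The new pair is therefore complementary. Strictness follows from the linear independence of complementary products \cite{HY}.
\end{proof}

\section{Minimal constituents}\label{sec-minimal}

This section proves the remaining statements. We use Weyl's inequality, which says that $c^\nu_{\lambda,\mu}\ne0$ implies $\nu_{a+b-1}\le\lambda_a+\mu_b$ (see \cite{Fu}), together with the following classical fact. The norm is Weyl group invariant.

\begin{lemma}\label{lem-prv}
Let $J$ be a set of simple roots of a reductive Lie algebra, and let $w_J$ be the longest element of $W_J$. Consider the constituents $V(\nu)$ of $V(\lambda)\otimes V(\mu)$ with $\lambda+\mu-\nu\in\mathbb ZJ$. One of them has $\nu\in W_J(\lambda+w_J\mu)$, and all of them satisfy $\|\nu\|\ge\|\lambda+w_J\mu\|$.
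\end{lemma}

\begin{proof}
For such $\nu$, the multiplicity equals the corresponding multiplicity for the Levi subalgebra of $J$. By \cite{PRV}, the Levi module with extremal weight $\lambda+w_J\mu$ occurs in that tensor product, and $\lambda+w_J\mu$ is a weight of every constituent.
\end{proof}

For $\mathfrak{gl}_n$, let $J$ correspond to an interval $[i,j]$ of rows. Then $\lambda+w_J\mu$ has entries $\lambda_a+\mu_{i+j-a}$ for $a\in[i,j]$, and entries $\lambda_a+\mu_a$ elsewhere.

\begin{proof}[Proof of Theorem~\ref{thm-main}, (i)$\Rightarrow$(ii)]
Let $i(g)$ and $j(g)$ count the $P$'s of colors $0$ and $1$ in the first $g$ positions of $\sigma$. Let $i'(g)$ and $j'(g)$ be these counts after recoloring. The height is $X=i-j$. Put $X'=i'-j'$.

We claim that $X(g)=X(g')$ implies $X'(g)=X'(g')$. Suppose not, with $g<g'$, and put $e=i(g')-i(g)=j(g')-j(g)$. After recoloring, one color has fewer than $e$ letters $P$ between $g$ and $g'$. By symmetry we may assume that $j'(g')<j'(g)+e$.

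Let $\ell$ be the length of $\sigma$, and let $N>2\ell$. Form $(\lambda,\mu)$ by inserting $N$ sites of type $E$ after position $g$ and another $N$ after position $g'$. Put $n=i(g)+j(g)+e$.

If $a+b=n+1$, then $\lambda_a+\mu_b\ge2N$. Indeed, if $a\le i(g)$ or $b\le j(g)$, one of the two parts is at least $2N$. Otherwise $a\le i(g')$ and $b\le j(g')$, so both parts are at least $N$. Lemma~\ref{lem-prv}, for the interval $[1,n]$, now gives a constituent $s_\nu$ of $s_\lambda s_\mu$ with $\nu_n\ge2N$.

On the other hand, take $a=i'(g)+1$ and $b=j'(g)+e$. Then $a+b=n+1$, while $\lambda^{S,T}_a\le N+\ell$ and $\mu^{S,T}_b\le\ell$. By Weyl's inequality, $s_\nu$ does not occur in the recolored product. This contradicts (i) and proves the claim.

Thus $X'=\phi(X)$ for some function $\phi$. A position of level $d$ lies in $S$ exactly when $\phi(d)-\phi(d-1)=-1$, so $S$ is a union of levels.

This argument does not use the order of the two letters at a site. Reversing the word and interchanging $P$ and $H$ conjugates all the partitions and preserves levels. The same argument therefore applies to $T$.
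\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-row}]
Clearly (i) implies (ii).

Assume (ii). Since $s_{\lambda+\mu}$ occurs in $s_{\lambda'}s_{\mu'}$, the partition $\lambda'+\mu'$ dominates $\lambda+\mu$. Hence $d=k-l\ge0$. Let $j>d$ with $j\ne k$, and let $J$ correspond to the interval $[l,j]$ if $j>k$, and to $[j-d,k]$ if $j<k$.

The vectors $\lambda+\mu$ and $\lambda'+\mu'$ agree modulo $\mathbb ZJ$. So (ii) and Lemma~\ref{lem-prv} give $\|\lambda'+w_J\mu'\|\le\|\lambda+w_J\mu\|$. The two vectors in this inequality differ only in the entries $x=\lambda_k+\mu_{j-d}$ and $y=\lambda_j+\mu_l$, which become $x-r$ and $y+r$. Therefore $2r(y-x+r)\le0$, which is the inequality in (iii).

Assume (iii), and put $d=k-l$ and $c=\lambda_k-\mu_l-r$. Taking $j$ large shows that $c\ge0$. The cell transfer theorem \cite[Theorem~5]{LPP} states that
\[
s_{\lambda/\alpha}\,s_{\nu/\beta}\le_s s_{(\lambda\wedge\nu)/(\alpha\wedge\beta)}\,s_{(\lambda\vee\nu)/(\alpha\vee\beta)},
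\]
where $\wedge$ and $\vee$ are the componentwise minimum and maximum. For large $n$ and $N$, apply it with
\[
\alpha=\varnothing,\qquad \nu=(N^d,\mu_1+c,\dots,\mu_n+c),\qquad \beta=(N^d,c^n).
\]
By (iii), $\lambda_j\le\nu_j$ for $j\ne k$, while $\lambda_k=\nu_k+r$. The left side is $s_\lambda s_\mu$, and the right side is $s_{\lambda'}s_{\mu'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rigid}]
The largest constituent determines $\theta=\lambda+\mu$. Put $\delta=\lambda-\mu=\sum_i\delta_i\varpi_i$. Since $w_J$ is an orthogonal involution,
\[
4\|\lambda+w_J\mu\|^2=\|(1+w_J)\theta\|^2+2(\delta,\delta-w_J\delta).
\]
By Lemma~\ref{lem-prv}, the set of constituents therefore determines $(\delta,\delta-w_J\delta)$ for every $J$. Taking $J$ to be a single node determines each $|\delta_i|$.

Suppose that $\delta_i,\delta_j\ne0$, and that $\delta$ vanishes at the interior nodes of the path $J$ from $i$ to $j$. Then
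\[
(\delta,\delta-w_J\delta)=C_i\delta_i^2+C_j\delta_j^2+2C\,\delta_i\delta_j,
\qquad C=(\varpi^J_i,\ \varpi^J_j-w_J\varpi^J_j),
\]
where the $\varpi^J$ are the fundamental weights of the root system of $J$, and $C_i,C_j$ depend only on $J$. Nonzero dominant weights of an irreducible root system have positive inner product, so $C>0$. Hence $\delta_i\delta_j$ is determined. The Dynkin diagram is connected, so $\delta$ is determined up to sign.
\end{proof}

\end{document}
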